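\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\cal}[1]{\mathcal{#1}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\uu}{\mathbf{u}}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem*{question}{Question}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}

\begin{document}
\title{On the Chern character of the Hodge bundle and modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $g\geq 2$, we determine all linear relations in the Chow ring of
$\Mb_g$ among the products of two components of the Chern character of the
Hodge bundle. They are governed by products of Eisenstein series. In
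codimension $2g$, the relations which do not follow from Mumford's are
counted by the cusp forms of weight $2g+2$. As applications, we obtain a
closed formula for the integrals of these products, and a modular necessary
condition for ${\cal M}_g$ to be a union of $g-1$ affine open sets.
\end{abstract}

\maketitle

\section{Introduction}

For $g\geq 2$ let ${\cal M}_g$ be the \emph{moduli space} of smooth complex
curves of genus $g$, and let $\Mb_g$ be its compactification by stable
curves. Looijenga conjectured that ${\cal M}_g$ is a union of $g-1$ affine
open sets \cite{HL98,FL08}. This problem is closely tied to the vanishing of
tautological classes; see \cite{H20} for an approach through strata of
abelian differentials.

Let ${\cal H}\to\Mb_g$ be the \emph{Hodge bundle}. Put
$\lambda_i=c_i({\cal H})$ and $p_k=k!\,\ch_k({\cal H})$ for $k\geq1$. All Chow
groups have rational coefficients. Mumford \cite{Mu83} showed that
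$c({\cal H})c({\cal H}^*)=1$. Let $R_g$ be the quotient of
$\Q[\lambda_1,\dots,\lambda_g]$ by this relation. In $R_g$ we have
\begin{equation}\label{mumford}
p_k=0\ \text{ if $k$ is even or $k>2g$},\qquad
p_{2g-1}=(-1)^{g-1}\lambda_g\lambda_{g-1}.
\end{equation}
Since $p_{2g-1}$ is zero in every smaller genus, it vanishes on the boundary
of $\Mb_g$. This is the class which detects the tautological ring of
${\cal M}_g$ in degree $g-2$ \cite{F99a}, and so accounts for the number
$g-1$ in the conjecture. Further relations among Hodge classes would provide
further classes with a simple behavior on the boundary.

\begin{question}
What is the kernel of the homomorphism $R_g\to CH^*(\Mb_g)$?
\end{question}

The ring $R_g$ injects into the Chow ring of a toroidal compactification of
the moduli space of principally polarized abelian varieties
\cite{vdG99,EV02}. Thus the kernel consists of relations which are specific
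to Jacobians. For small $g$ it can be examined with Faber's algorithm
\cite{F99b}. We answer the question in every genus for the classes which are
quadratic in the Chern character.

Let $E_k=1-\frac{2k}{B_k}\sum_{n\geq1}\sigma_{k-1}(n)q^n$ be the Eisenstein
series of even weight $k$, and let a prime denote $q\,d/dq$. For $w\geq3$ put
\begin{align*}
F_{w,h}&=E_{2h}E_{2w-2h}\qquad(2\leq h\leq w-2),\\
F_{w,1}=F_{w,w-1}&=E_2E_{2w-2}-\tfrac{6}{w-1}E_{2w-2}'.
\end{align*}
These series belong to the space $M_{2w}$ of modular forms of weight $2w$ for
${\rm SL}_2(\mathbb{Z})$ with rational coefficients. Define
\[\Theta_w=\sum_{h=1}^{w-1}F_{w,h}\;p_{2h-1}\,p_{2w-2h-1}
\ \in\ M_{2w}\otimes CH^{2w-2}(\Mb_g).\]

\begin{theo}\label{main}
$\Theta_w=0$ on $\Mb_g$ for all $w>g\geq2$.
\end{theo}

The constant term of this identity follows from Mumford's relation. The other
Fourier coefficients give relations which to our knowledge are new. The first
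example is $g=5$, $w=6$, where the theorem reads
\[5\,p_3p_7=-3\,p_1p_9,\qquad 5\,p_5^2=-4\,p_1p_9.\]
Our second result says that no relation is missing.

\begin{theo}\label{complete}
Consider on $\Mb_g$ the products $p_ap_b$ with $a\geq b$ odd and $a+b=2w-2$.
\begin{enumerate}
\item If $w\leq g$, they are linearly independent.
\item If $w>g$, those with $2b+3\leq a\leq 2g-1$ form a basis of their span.
Every linear relation among the products is a combination of the relations in
Theorem \ref{main} and the relations $p_ap_b=0$ for $a>2g$.
\item If $w=g+1$, the span of the products in $R_g$ meets the kernel of
$R_g\to CH^*(\Mb_g)$ in a subspace whose dimension is that of the space of
cusp forms of weight $2g+2$.
\end{enumerate}
\end{theo}

In particular, the kernel is nonzero in degree $2g$ for $g=5$ and for all
$g\geq7$. In top degree the relations determine all integrals.

\begin{theo}\label{integrals}
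Let $g\geq3$ be odd and let $a,b$ be odd with $a+b=3g-3$. Then
\[\int_{\Mb_g}\ch_a\ch_b=\frac{B_{a+1}B_{b+1}}{(a+1)!\,(b+1)!}\cdot
\frac{\binom{g}{a-g}+\binom{g}{b-g}-\binom{g-3}{a-g}-c_g\binom{g-1}{a-g+1}}
{2^{2g-1}\,g\,(2g-1)!!},\]
where $c_g=\frac{2g(2g-1)}{(g-1)(g-2)}-\frac{g}{2(2g+1)}$.
\end{theo}

For instance, $\int_{\Mb_7}\ch_7\ch_{11}=0$. This value and the above relations
in genus five agree with the classes of the Jacobian loci computed in
\cite{F99b}.

Finally we return to Looijenga's conjecture. Let
$\Delta_0,\dots,\Delta_{\lfloor g/2\rfloor}$ be the boundary divisors, and
understand restriction to them as pull-back by the gluing maps.

\begin{theo}\label{cover}
Let $g\geq3$. On $\Mb_g$, the class $(-1)^g\Theta_g$ restricts to zero on
$\Delta_0$ and to $2F_{g,h}\lambda_g\lambda_{g-2}$ on $\Delta_h$ for $h\geq1$.
If ${\cal M}_g$ is a union of $g-1$ affine open sets, then the modular form
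$(-1)^g\int_{\Mb_g}\Theta_g\lambda_1^{g-1}$ is a non-negative linear
combination of the forms $F_{g,h}$.
\end{theo}

We know of no genus in which this condition fails, and we do not decide the
conjecture.

The proof of Theorem \ref{main} uses tools from the theory of the double
ramification hierarchy \cite{B15,BDGR18,BGR19}. Its geometric input is a form
of the \emph{master relation} of Blot, Lewa\'nski and Shadrin \cite{BLS24},
which Blot, Sauvaget and Shadrin established by localization \cite{BSS25}. The
new step is that after two pairs of marked points are glued, the operators in
this relation contribute only a three term coboundary. An argument of Skoruppa
\cite{S93} converts such coboundaries into identities among Eisenstein series.
The shape of $\Theta_w$ was suggested by the modular forms which arise from
maps to elliptic curves \cite{OP18,GL24,COP24}, but these works are not used
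in the proof.

Section \ref{gluing} sets up a calculus for gluing double ramification cycles
to classes on moduli spaces, and Section \ref{localization} contains the
localization formula. The three term relation is derived in Section
\ref{threeterm}. Theorems \ref{main}, \ref{complete} and \ref{integrals} are
deduced in Section \ref{eisenstein}, and Theorem \ref{cover} in Section
\ref{affine}.

\section{Gluing double ramification cycles}\label{gluing}

In this section we introduce two operators $X$ and $U$ and establish their
formal properties.

We agree that $\Mb_{0,1}$ and $\Mb_{0,2}$ are points, with fundamental classes
$\ee$ and $\uu$. Gluing two marked points and stabilizing defines a
push-forward in Chow groups, denoted by $\star$. Gluing $\ee$ to a marked point
is the push-forward which forgets that point, and gluing $\uu$ has no effect.
Iterated gluings can be carried out in any order.

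A \emph{tensor} with a finite set $N$ of \emph{legs} is a formal series of terms
$\bigotimes_v\alpha_v$, where $N$ is partitioned into non-empty sets $N_v$ and
$\alpha_v\in CH_*(\Mb_{g_v,N_v})$. Only finitely many terms of each topological
type are allowed. We attach to such a term the numbers
\[r=\sum_v(2g_v-2+|N_v|),\qquad o=\sum_v(\dim\alpha_v-g_v+1-|N_v|),\]
and we call $o$ its \emph{order}. Gluing two legs preserves $r$ and raises the
order by one. The classes $\ee$ and $\uu$ have order $0$ and $-1$. We also write
$r$ for the operator which multiplies each term by its value of $r$.

For a tuple $a=(a_1,\dots,a_k)$ and $I\subset\{1,\dots,k\}$, let $a_I$ be the
corresponding subtuple and $A_I$ its sum, and put $A=a_1+\dots+a_k$. We call
$a_i$ the \emph{weight} of the $i$-th leg. Fix two indeterminates $x,y$.

\begin{definition}
A \emph{potential} $F$ is a collection of classes
\[F_g(a)\in CH_*(\Mb_{g,k})[a_1,\dots,a_k,A^{-1}]\qquad(g\geq0,\ k\geq1),\]
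equivariant under permutations. We put $F(a)=\sum_gF_g(a)$, and we call $F$
\emph{polynomial} if $A^{-1}$ does not occur.

A \emph{function} $F$ assigns equivariantly to each $a\in(\Q x+\Q y)^k$,
$k\geq0$, a tensor $F(a)$ with legs $1,\dots,k$ and coefficients in $\Q(x,y)$.
Functions are multiplied by the rule
$(FG)(a)=\sum_IF(a_I)\otimes G(a_{I^c})$.
\end{definition}

A potential $F$ defines a function $F^\times$, equal to $F(a)$ if $A\neq0$ and to
zero otherwise. A polynomial potential also defines a function $F^0$, equal to
$F(a)$ if $k\geq1$ and $A=0$, and to zero otherwise. We view $\ee$ and $\uu$ as
potentials with a single nonzero component.

For $2g-2+k>0$ and integers $a_i$ with $A=0$, let ${\rm DR}_g(a)$ be the
\emph{double ramification cycle}. It is the push-forward to $\Mb_{g,k}$ of the
virtual class of the space of rubber maps to $(\mathbb{P}^1,0,\infty)$ with
ramification $a$. Over curves of compact type we have
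\begin{equation}\label{hain}
{\rm DR}_g(a)=\theta(a)^g/g!
\end{equation}
by \cite{Ha13,GZ14,MW13}. Here $\theta(a)$ is the pull-back of the theta divisor
by the Abel Jacobi section. It is a quadratic form in $a$, it has degree
$ga_i^2$ on the fibers of the map forgetting the $i$-th point, and it is a
pull-back by this map if $a_i=0$. Since $\lambda_g$ vanishes on the complement of
the curves of compact type, the class
\[H_g(a)=(2g-2+k)\,\lambda_g\,{\rm DR}_g(a)\]
is a homogeneous polynomial of degree $2g$ on the hyperplane $A=0$. Its order is
$-2$. We extend $H$ to a polynomial potential, homogeneous of the same degrees
and without unstable components.

On potentials and on functions define
\begin{equation}\label{defX}
(XF)(a)=\sum_{I\neq\emptyset}A_I\;F(a_{I^c},A_I)\star H(a_I,-A_I),
\end{equation}
where the last legs of the two factors are glued. The operator $X$ lowers the
order by one. It commutes with multiplication by $A$, with $F\mapsto F^\times$
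and with $F\mapsto F^0$. Both $X$ and $r$ are derivations of the algebra of
functions.

\begin{lemma}\label{congruences}
The following congruences of polynomial potentials hold.
\begin{enumerate}
\item $X\ee\equiv A\uu \pmod{A^3}$.
\item $X\uu\equiv A(r+1)H \pmod{A^2}$.
\item $XH\equiv0 \pmod A$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $(X\ee)_g(a)=A\,\pi_*H_g(a,-A)$, where $\pi$ forgets the last point. For
$g=0$ this is $A\uu$ if $k=2$ and zero otherwise. For $g\geq1$ we show that
$\pi_*H_g(a,-A)$ is divisible by $A^2$, as observed in \cite{BDGR18}. On a line
transverse to the hyperplane $A=0$, write
$\theta(a,-A)=\pi^*\theta_0+A\theta_1+A^2\theta_2$. The fiber degree is $gA^2$, so
$\pi_*\theta_1=0$. The claim now follows from (\ref{hain}) and the projection
formula.

Next, Euler's identity gives modulo $A^2$
\[(X\uu)_g(a)=\sum_i(A-a_i)H_g(a_1,\dots,a_i-A,\dots,a_k)
\equiv A(k-1+2g)H_g(a),\]
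which is (2). Finally let $A=0$ and take $F=H$ in (\ref{defX}). The term with
$I^c=\emptyset$ vanishes, and the remaining terms cancel in pairs $I,I^c$. This
shows (3).
\end{proof}

Write $X=\sum_{j\geq1}X_j$, where $X_j$ raises $r$ by $j$. Define
$U=\sum_{j\geq0}U_j$ by
\begin{equation}\label{defU}
U_0=1,\qquad jU_j=-\sum_{i=1}^jX_iU_{j-i}.
\end{equation}

\begin{lemma}\label{U}
We have $Ur=(r+X)U$, and $U(FG)=U(F)U(G)$ for all functions $F,G$. Furthermore,
\[U\ee\equiv\ee-A\uu+A^2H \pmod{A^3}.\]
\end{lemma}
\begin{proof}
The first identity restates (\ref{defU}). As the $X_i$ are derivations, the
functions $\sum_iU_i(F)U_{j-i}(G)$ satisfy the same recursion as $U_j(FG)$. This
gives the second identity.

Since $r\ee=-\ee$, we have $(r+1+X)U\ee=0$. By Lemma \ref{congruences}, the
potential $\ee-A\uu+A^2H$ solves this equation modulo $A^3$. A solution modulo
$A^3$ is determined recursively by its component with $r=-1$, which is $\ee$ in
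both cases.
\end{proof}

\section{A localization formula}\label{localization}

Let $W^{\rm st}$ be the polynomial potential with components
$\prod_i(1-a_i\psi_i)^{-1}$ for $2g-2+k>0$ and without unstable components. Put
\[W=W^{\rm st}+A^{-2}\ee+A^{-1}\uu.\]
The following is the version of the master relation \cite{BLS24,BSS25} which we
need. We include its proof.

\begin{proposition}\label{master}
All terms of the potential $L=UW$ have order at least zero.
\end{proposition}
\begin{proof}
The only unstable term of $L$ is $A^{-2}\ee$. Let $2g-2+k>0$. Since $L_g(a)$ is
rational in $a$, we may assume that the $a_i$ are positive integers.

Let ${\cal K}$ be the space of stable maps of genus $g$ to $\mathbb{P}^1$ relative
to $\infty$, with $k$ labeled points of orders $a_i$ over $\infty$. Its virtual
dimension is $2g-2+k+A$. Let $V\to{\cal K}$ be the vector bundle of rank $g-1+A$
with fiber $H^1(C,f^*{\cal O}(-1))$. Let $\mathbb{C}^*$ act on $\mathbb{P}^1$ with
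tangent weight $t$ at $0$, and on ${\cal O}(-1)$ with weight $-t$ at $0$ and weight
zero at $\infty$. The push-forward of $e(V)\cap[{\cal K}]^{\rm vir}$ to $\Mb_{g,k}$
has the form $\sum_{j\geq0}t^j\alpha_j$ with $\dim\alpha_j=g-1+k+j$. So it suffices
to show that its value at $t=1$ is $\pm L_g(a)$. We use relative virtual
localization \cite{GV05}.

{\sl Step 1: The fixed loci.} A fixed map consists of vertices over $0$, of edges
which are totally ramified covers of $\mathbb{P}^1$, and possibly of a rubber map
over $\infty$. Suppose that a connected component of the rubber meets at least two
edges. Then the normalization sequence shows that $V$ has a trivial subbundle of
weight zero, and $e(V)=0$. Thus we may assume that each rubber component meets
exactly one edge. There is then a single vertex over $0$, of genus $g_0$, with
edges of degrees $b_1,\dots,b_s$.

At $t=1$, the vertex and the edges contribute
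\[\frac{c({\cal H}^*)}{\prod_i(1-b_i\psi_i)}\prod_i\frac{b_i^{b_i}}{b_i!}
\qquad\text{and}\qquad
(-1)^{g_0-1+A}\,c({\cal H})\prod_i\frac{b_i!}{b_i^{b_i}}.\]
The first factor comes from the normal bundle and the automorphisms, and the
second from $e(V)$. By Mumford's relation their product is
$(-1)^{g_0-1+A}W_{g_0}(b)$. The unstable terms of $W$ are the usual contributions
of unstable vertices. The locus without rubber therefore yields
$(-1)^{g-1+A}W_g(a)$.

Otherwise the rubber has components of genera $g_1,\dots,g_s$, which carry the
blocks $I_1,\dots,I_s$ of a partition of the legs, with $b_i=A_{I_i}$. Let
${\cal R}$ be the space of these rubber maps, let
$\epsilon:{\cal R}\to\prod_i\Mb_{g_i,|I_i|+1}$ be the forgetful map, and let $\Psi$
be the cotangent class of the target at the end where the edges are attached. Put
\[\rho_m=\prod_ib_i\lambda_{g_i}\cdot\epsilon_*(\Psi^m\cap[{\cal R}]^{\rm vir}).\]
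The rubber contributes the gluing multiplicity $\prod b_i$, the factor
$(-1-\Psi)^{-1}$, and the factor $\prod(-1)^{g_i}\lambda_{g_i}$ of $e(V)$. Let
$R_{m,j}$ be the sum of the classes $W(b)\star\rho_m$ over all partitions and
genera with $\sum_i(2g_i-1+|I_i|)=j$. Up to the sign $(-1)^{g-1+A}$, the
localization formula gives the genus $g$ part of
\begin{equation}\label{loc}
W+\sum_{j\geq1}\sum_{m\geq0}(-1)^{m+1}R_{m,j}.
\end{equation}

{\sl Step 2: Rubber calculus.} If at least two rubber components are stable, then
$\rho_0=0$ (see Section 2 of \cite{BSSZ15}). If exactly one is stable, then
$\rho_0$ is $b_i\lambda_{g_i}{\rm DR}_{g_i}$ on this component and $\uu$ on the
others, whose automorphisms cancel their factors $b_i$. Hence $jR_{0,j}=X_jW$.

For $m\geq1$ we argue as in Section 1.5 of \cite{MP06}. Add a marked point $z$ and
multiply by $\psi_z$. By the dilaton equation, this multiplies $\rho_m$ by $j$. On
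the space with the additional point, $\Psi$ is represented by the divisor on which
the target breaks, with $z$ on the part which carries the legs. We apply this to
one factor $\Psi$ and use the splitting formula.

The classes $\lambda_{g_i}$ kill the splittings whose dual graph has a cycle. So
each component of the part with the legs is attached by a single node. If this part
has $r=i$, then forgetting $z$ gives a factor $i$. By the case $m=0$, the effect of
this part is the operator $X_i$. The other part carries $\Psi^{m-1}$. Thus
\[jR_{m,j}=\sum_{i=1}^{j-1}X_iR_{m-1,j-i}.\]
Comparison with (\ref{defU}) shows that (\ref{loc}) equals $UW$.
\end{proof}

\begin{example}
For $g=k=1$ we get $L_1(a)=1+a\psi_1-a\lambda_1$, and the proposition says that
$\psi_1=\lambda_1$ on $\Mb_{1,1}$.
\end{example}

\section{A three term relation}\label{threeterm}

For odd $j$, the Grothendieck Riemann Roch theorem \cite{Mu83,F99b} gives on
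$\Mb_{g,k}$
\begin{equation}\label{grr}
p_j=\frac{B_{j+1}}{j+1}D_j,\qquad
D_j=\kappa_j-\sum_i\psi_i^j+
\frac12\iota_*\sum_{m+n=j-1}(-1)^n\psi^m\bar\psi^n.
\end{equation}
Here $\iota$ is the union of the gluing maps, and $\psi,\bar\psi$ belong to the two
ordered branches of the node. Put $D(x)=\sum_{j\text{ odd}}D_jx^j$. This class is
zero on the unstable spaces, and under a gluing map it pulls back to the sum of the
corresponding classes of the factors.

Let $f$ be a polynomial on the plane $z_1+z_2+z_3=0$ which is invariant under
permutations and under $z\mapsto-z$. We call
\[\delta f(x,y)=f(x,y,-x-y)-f(x,-y,y-x)\]
a \emph{coboundary}. This section is devoted to the proof of

\begin{proposition}\label{coboundary}
Let $w>g\geq2$. The component of $D(x)D(y)$ in $CH^{2w-2}(\Mb_g)$ is a coboundary
$\delta f$, where $f$ is homogeneous of degree $2w-2$ with coefficients in this
group.
\end{proposition}

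Fix $g\geq2$. For a function $F$, glue the first leg of the tensor $F(x,-x,y,-y)$ to
the second and the third leg to the fourth. Keep only the terms which yield a
connected curve of genus $g$, and multiply by $xy/4$. This defines
\[T(F)\in CH_*(\Mb_g)\otimes\Q(x,y).\]

\begin{lemma}\label{trace}
$D(x)D(y)=T(Z)$ for the function $Z=(W^{\rm st})^0+\exp(W^\times)$.
\end{lemma}
\begin{proof}
Write ${\rm gl}_\gamma$ for the genus $\gamma$ part of the result of gluing the legs
of weights $y$ and $-y$, and put
\[\omega(a_i)=\frac{a_i}{y}+\frac{a_iy}{a_i^2-y^2}.\]
We claim that for $2\gamma-2+k>0$, with the convention $W_\gamma=1$ if $k=0$,
\begin{multline}\label{oneloop}
\Bigl(D(y)+\sum_i\omega(a_i)\Bigr)W_\gamma(a)\\
=\frac y2\,{\rm gl}_\gamma\Bigl(W(a,y,-y)+
\sum_IW(a_I,y)\otimes W(a_{I^c},-y)\Bigr).
\end{multline}

The terms on the right hand side without an unstable factor put the class
$\frac y2(1-y\psi)^{-1}(1+y\bar\psi)^{-1}$ on a node. Its part which is even in $y$
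is antisymmetric in the branches and pushes forward to zero. Its odd part gives the
boundary terms of (\ref{grr}). By the string equation, the two terms with a factor
$\ee$ add up to
\[\frac1{2y}\pi_*\bigl(W_\gamma(a,y)+W_\gamma(a,-y)\bigr)
=\Bigl(\frac Ay+\sum_{j\text{ odd}}\kappa_jy^j\Bigr)W_\gamma(a).\]
The two terms with a factor $\uu$ carrying the $i$-th leg replace
$(1-a_i\psi_i)^{-1}$ by
\begin{multline*}
\frac{y}{2(a_i+y)(1+y\psi_i)}+\frac{y}{2(a_i-y)(1-y\psi_i)}\\
=\Bigl(\frac{a_iy}{a_i^2-y^2}-\sum_{j\text{ odd}}\psi_i^jy^j\Bigr)
\frac1{1-a_i\psi_i}.
\end{multline*}
This proves (\ref{oneloop}). The formula also holds for $(\gamma,k)=(0,1)$, where
both sides equal $a_1\ee/(y(a_1^2-y^2))$.

The case $k=0$ expresses $D(x)$ as $\frac x2$ times the gluing of
$W(x,-x)+W(x)\otimes W(-x)$. Multiply by $D(y)$ and apply (\ref{oneloop}) to each
factor. The terms with $\omega$ cancel because $\omega(x)+\omega(-x)=0$. What remains
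is $xy/4$ times a sum over the partitions of the legs $x,-x,y,-y$ which yield a
connected curve, each taken once and with a factor $W$ for each block. A block of
total weight zero can occur only if it is the sole block, and then it is stable. So
this expression is $T(Z)$.
\end{proof}

Call a potential \emph{tame} if it is the sum of a polynomial potential and a rational
linear combination of $A^{-2}\ee$ and $A^{-1}\uu$. Call a function \emph{tame} if it is a
linear combination, finite for each number of legs, of functions $K^0$ with $K$ polynomial
and of products $F_1^\times\cdots F_n^\times$ with all $F_i$ tame. By Lemma
\ref{congruences}, the operators $X_j$ preserve tameness. The next lemma is the main
step.

\begin{lemma}\label{invariance}
If $F$ is a tame function, then $T(X_jF)$ is a coboundary for every $j$.
\end{lemma}
\begin{proof}
In this proof $H$ stands for its component with $r=j$. Expand $(X_jF)(x,-x,y,-y)$ by
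(\ref{defX}), and name the legs by their weights. The subsets $I$ with $A_I=0$ do not
contribute.

The subsets $\{x\}$ and $\{-x\}$ give the same glued class, namely $F(x,-x,y,-y)$ with
$H(-x,x)$ inserted between its first two legs. Their coefficients are $x$ and $-x$, so
they cancel. Likewise the subsets $\{x,y,-y\}$ and $\{-x,y,-y\}$ both give $F(x,-x)$ glued
to $H(-x,x,y,-y)$, with opposite coefficients. The same holds with $x$ and $y$ exchanged.

We are left with the four subsets $\{\pm x,\pm y\}$. For $z=(z_1,z_2,z_3)$ of sum zero,
let $\vartheta(z)$ be the genus $g$ part of the class obtained by gluing the three legs of
$H(z)$ to the corresponding legs of $F(-z)$. For pairwise independent $z_i$ it is given by
a symmetric rational function of $z$. Put
$\zeta(z)=-\frac14z_1z_2z_3\vartheta(z)$. For signs $s,s'$, the subset $\{sx,s'y\}$
contributes
\[\frac{xy}4(sx+s'y)\,\vartheta(sx,s'y,-sx-s'y)
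=ss'\,\zeta(sx,s'y,-sx-s'y).\]
Hence $T(X_jF)=\delta f$ for the even symmetric function $f(z)=\zeta(z)+\zeta(-z)$.

It remains to see that $f$ is a polynomial. The poles of $\vartheta$ lie on the lines
$z_i=0$. By tameness, a term of $F(-z)$ has a pole of order at most two along $z_3=0$,
unless it is a multiple of $z_3^{-3}\,\uu\otimes\ee$ with $\ee$ on the third leg. Such a
term is glued to $H_{g-1}(z)$, and $g-1\geq1$. By Lemma \ref{congruences}(1), gluing $\ee$
to the third leg of this class produces a factor $z_3^2$.

Thus $z_1z_2z_3f$ is an odd symmetric polynomial. The symmetric polynomials on the plane
are generated by $z_1^2+z_2^2+z_3^2$ and $z_1z_2z_3$, so each odd one is divisible by
$z_1z_2z_3$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{coboundary}]
Since gluing preserves $r$, Lemma \ref{trace} gives
\[(2g-2)D(x)D(y)=T(rZ),\qquad
rZ=(rW^{\rm st})^0+(rW)^\times\exp(W^\times).\]
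The function $rZ$ is tame. By (\ref{defU}) and Lemma \ref{invariance}, each
$T(U_jrZ)$ with $j\geq1$ is a coboundary, and only finitely many are nonzero. So $T(rZ)$
differs from $T(UrZ)$ by a coboundary. By Lemma \ref{U},
\[UrZ=(UrW^{\rm st})^0+(UrW)^\times\exp(L^\times),\qquad UrW=(r+X)L.\]

By Proposition \ref{master}, the terms of $L$ have order at least $0$, and hence those of
$UrW$ have order at least $-1$. Moreover,
\[UrW^{\rm st}=UrW+A^{-2}U\ee.\]
By Lemma \ref{U}, the terms of order less than $-2$ on the right hand side are divisible
by $A$, so they do not occur in $(UrW^{\rm st})^0$.

Therefore all terms of $UrZ$ have order at least $-2$, and after two gluings they have
order at least zero. This means that $T(UrZ)$ only contains classes of dimension at least
$g-1$, that is, of codimension at most $2g-2$. The proposition follows by taking the
component of codimension $2w-2$ and of degree $2w-2$ in $x,y$.
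\end{proof}

\section{Eisenstein series}\label{eisenstein}

We now translate the three term relation into modular forms. Put $\beta_h=B_{2h}/2h$ and
$I(f)=\int_0^1f(t,1-t,-1)\,dt$. The next lemma and its proof are essentially due to
Skoruppa \cite{S93}.

\begin{lemma}\label{skoruppa}
Let $w\geq3$ and let $\delta f=\sum_{h=1}^{w-1}d_hx^{2h-1}y^{2w-2h-1}$ be a coboundary,
with $f$ homogeneous of degree $2w-2$. Then
\[\sum_hd_h\beta_h\beta_{w-h}F_{w,h}=-2\beta_wI(f)E_{2w}.\]
\end{lemma}
\begin{proof}
Put $\phi(a,b)=f(a,-b,b-a)$. The symmetries of $f$ give $d_h=d_{w-h}$ and
\[\delta f(a,b)=\phi(a,-b)-\phi(a,b),\qquad
\phi(a,-b)=\phi(a,a+b)=\phi(a+b,b).\]
Sum $\delta f(a,b)$ over the solutions of $am+bn=N$ in positive integers. The
substitution $(a,b,m,n)\mapsto(a,a+b,m-n,n)$ shows that the terms $\phi(a,-b)$ with $m>n$
cancel the terms $\phi(a,b)$ with $a<b$. Similarly, those with $m<n$ cancel those with
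$a>b$. Since $\phi(\ell,\ell)=\phi(\ell,0)$, the sum equals
\[\sum_{\ell\mid N}\Bigl(\sum_{j=1}^\ell\phi(\ell,j)-\frac N\ell\,\phi(\ell,0)\Bigr).\]
As $\phi(\ell,\ell-t)=\phi(\ell,t)$, the Euler Maclaurin formula yields
\[\sum_{j=1}^\ell\phi(\ell,j)=I(f)\ell^{2w-1}+\sum_h\beta_hd_h\ell^{2w-2h-1}.\]

Let $G_{2h}=-\frac12\beta_hE_{2h}=-\frac12\beta_h+\sum_n\sigma_{2h-1}(n)q^n$. We have shown
that the two sides of
\[\sum_hd_hG_{2h}G_{2w-2h}=I(f)G_{2w}-\phi(1,0)G_{2w-2}'\]
have the same coefficient of $q^N$ for all $N\geq1$. Both sides are quasimodular of weight
$2w$, so they are equal. Consequently the two sides of the identity in the lemma differ by
a multiple of $E_{2w-2}'$. They are modular and $E_{2w-2}'$ is not, so this multiple is
zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $f$ be as in Proposition \ref{coboundary}. By (\ref{grr}) and Lemma \ref{skoruppa} we
have $\Theta_w=-2\beta_wI(f)E_{2w}$. Thus it suffices to show that the constant term
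$\sum_hp_{2h-1}p_{2w-2h-1}$ of $\Theta_w$ vanishes.

Let $c(t)=\sum\lambda_it^i$, with derivative $\dot c$. The series
$S(t)=\sum_kp_kt^{k-1}=\dot c(t)/c(t)$ is even, and $c(t)c(-t)=1$. Hence in $R_g$ we have
\begin{equation}\label{constant}
S(t)^2=\dot c(t)\,\dot c(-t).
\end{equation}
Since $\lambda_g^2=0$, the right hand side has no component of codimension at least $2g$.
Therefore $I(f)=0$ and $\Theta_w=0$.
\end{proof}

For the remaining results we use two cases of Faber's intersection number formula
\cite{F99a,LX09}. For $\gamma\geq2$ and $0\leq b\leq\gamma-2$,
\begin{align}
\int_{\Mb_\gamma}\lambda_\gamma\lambda_{\gamma-1}\kappa_{\gamma-2}
&=\frac{|\beta_\gamma|}{2^{2\gamma-1}(2\gamma-1)!!},\label{faber1}\\
\frac{\int_{\Mb_\gamma}\lambda_\gamma\lambda_{\gamma-1}\kappa_b\kappa_{\gamma-2-b}}
{\int_{\Mb_\gamma}\lambda_\gamma\lambda_{\gamma-1}\kappa_{\gamma-2}}
&=\frac{(2\gamma-1)!!}{(2b+1)!!\,(2\gamma-3-2b)!!}-1>0.\label{faber2}
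\end{align}

\begin{proof}[Proof of Theorem \ref{complete}]
(1) Let $w\leq g$. By attaching a fixed curve, a relation on $\Mb_g$ gives the same relation
on $\Mb_w$. Pull it back to $\Mb_{h,1}\times\Mb_{w-h,1}$. In cohomology, the component of
complex bidegree $(2h-1,2w-2h-1)$ only receives a contribution from $p_{2h-1}p_{2w-2h-1}$.
This contribution is a positive multiple of $p_{2h-1}\otimes p_{2w-2h-1}$, which is nonzero
by (\ref{mumford}) and (\ref{faber1}). So all coefficients of the relation vanish.

(2) Call $p_ap_b$ \emph{reduced} if $a\geq2b+3$. Suppose that there is a nontrivial
relation among the reduced products with $a\leq2g-1$, and let $a=2\gamma-1$ be the smallest
value which occurs in it. The relation also holds on $\Mb_\gamma$, where its other terms
vanish by (\ref{mumford}). Thus $\lambda_\gamma\lambda_{\gamma-1}\kappa_b=0$. But
$b\leq\gamma-2$, which contradicts (\ref{faber2}).

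Let $Y$ be the vector space with the $\lfloor w/2\rfloor$ symbols $p_ap_b$ as a basis. Let
$K\subset Y$ be the subspace obtained by applying linear functionals on $M_{2w}$ to
$\Theta_w$. By Rankin's identity and the Eichler Shimura theorem, $M_{2w}$ is spanned by
$E_{2w}$ and the forms $F_{w,h}$ \cite{KZ84}. Lemma \ref{skoruppa} for
$f=(z_1^2+z_2^2+z_3^2)^{w-1}$ shows that $E_{2w}$ can be omitted. Hence
\[\dim Y/K=\lfloor w/2\rfloor-\dim M_{2w}=\lfloor(w-1)/3\rfloor,\]
and this is the number of reduced products. On $\Mb_{w-1}$ the elements of $K$ vanish and
all reduced products are independent. So the reduced products form a basis of $Y/K$. On
$\Mb_g$ with $g<w$, the elements of $K$ and the products with $a>2g$ vanish, and the other
reduced products are independent. This proves (2).

(3) Let $w=g+1$. By (2), the kernel of $Y\to CH^*(\Mb_g)$ has dimension $\dim M_{2g+2}$. We
have to show that the kernel of $Y\to R_g$ has dimension one. It is nonzero by
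(\ref{constant}).

Let $Q_\mu$ be the Schur $Q$-polynomial of a strict partition $\mu$, with
$Q_{(i)}=\lambda_i$. Those with all parts at most $g$ form a basis of $R_g$, and the others
vanish \cite{P91}. By Morris's rule (Chapter 10 of \cite{HH92}), for odd $k$ the product
$p_kQ_\mu$ involves precisely those $Q_\nu$ for which $\nu$ arises from $\mu$ by adding $k$
to a part, by adjoining a part $k$, or by adjoining two parts with sum $k$.

Put $m=\lceil w/2\rceil$ and let $1\leq h<\lfloor w/2\rfloor$. The numbers
\[1,\qquad 2h-2,\qquad 2m-2,\qquad 2g+3-2h-2m\]
are distinct, lie between $0$ and $g$, and add up to $2g$. Let $\mu$ be the partition they
define. There are exactly two ways to group them into pairs with odd sums. Hence $Q_\mu$
occurs in exactly two of our products, namely $p_{2h-1}p_{2g+1-2h}$ and
$p_{2m-1}p_{2g+1-2m}$. So in a relation which holds in $R_g$, the coefficient of the latter
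product determines all the others.
\end{proof}

\begin{proof}[Proof of Theorem \ref{integrals}]
Let $2w-2=3g-3$ and $n=(g-1)/2$. Let ${\cal P}$ be the space of coboundaries $\delta f$ with
$f$ rational, homogeneous of degree $3g-3$, and $I(f)=0$. The symmetric polynomials of this
degree form a space of dimension $n+1$ on which $I$ is nonzero. Hence
$\dim{\cal P}\leq n$.

By the proof of Theorem \ref{main}, in every genus less than $w$, any linear functional on
$CH^{2w-2}$ maps $D(x)D(y)$ into ${\cal P}$. By Theorem \ref{complete} in genus $w-1$, the
coefficients of $y,y^3,\dots,y^{2n-1}$ of such an element can be prescribed arbitrarily. So
these $n$ coefficients are coordinates on ${\cal P}$.

Consider the element $\int_{\Mb_g}D(x)D(y)$ of ${\cal P}$. Its first $n-1$ coordinates vanish
by (\ref{mumford}). By (\ref{grr}) and (\ref{faber1}), the last one is
\[\int_{\Mb_g}D_{2g-1}D_{g-2}=\frac1{2^{2g-1}(2g-1)!!}.\]
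On the other hand, let
\[f=-\sum_{\rm cyclic}(z_1z_2)^gz_3^{g-3}-c_g(z_1z_2z_3)^{g-1}.\]
In terms of Euler's beta function, the choice of $c_g$ gives
\[I(f)=2{\rm B}(g+1,g-2)-{\rm B}(g+1,g+1)-c_g{\rm B}(g,g)=0.\]
For odd $a,b$, the coefficient of $x^ay^b$ in $\frac12\delta f$ is
\[\binom{g}{a-g}+\binom{g}{b-g}-\binom{g-3}{a-g}-c_g\binom{g-1}{a-g+1}.\]
This is zero for $b<g-2$ and equals $g$ for $b=g-2$. Hence
$\int D(x)D(y)=\frac12\delta f/(2^{2g-1}g\,(2g-1)!!)$, and the theorem follows from
(\ref{grr}).
\end{proof}

\section{Coverings by affine open sets}\label{affine}

In this last section we examine $\Theta_w$ in genus $w$, the first genus in which it does
not vanish.

\begin{proof}[Proof of Theorem \ref{cover}]
The pull-back of $\Theta_g$ to $\Mb_{g-1,2}$ comes from $\Mb_{g-1}$ and vanishes by Theorem
\ref{main}. On $\Mb_{h,1}\times\Mb_{g-h,1}$ the class $p_k$ pulls back to
$p_k\otimes1+1\otimes p_k$. The terms of $\Theta_g$ with both classes on the same factor add
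up to zero, by Theorem \ref{main} or, for a factor of genus one, by (\ref{mumford}). Again by
(\ref{mumford}), the mixed terms reduce to
\[2F_{g,h}\,p_{2h-1}\otimes p_{2g-2h-1}=2(-1)^gF_{g,h}\,\lambda_g\lambda_{g-2}.\]
This proves the first assertion.

Now assume that ${\cal M}_g$ is a union of $g-1$ affine open sets. Their complements are
divisors without a common point. The rational Picard group of ${\cal M}_g$ is generated by
$\lambda_1$ \cite{AC87}, so these divisors are the zero sets of sections of powers of
$\det{\cal H}$. For $g\geq3$ the boundary of the normalized Satake compactification has
codimension at least two, and $\lambda_1$ is ample on this compactification. After taking
powers, the sections therefore extend to sections on $\Mb_g$ of a single positive and
globally generated power of $\det{\cal H}$.

Their common zeros lie in the boundary. The localized top Chern class of a globally generated
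bundle is represented by a non-negative cycle on the zero locus (Sections 12.1 and 14.1 of
\cite{Fu84}). Hence $\lambda_1^{g-1}=\sum_h\xi_h$, where $\xi_h$ is a non-negative rational
cycle supported on $\Delta_h$. By the first assertion,
\[(-1)^g\int_{\Mb_g}\Theta_g\lambda_1^{g-1}
=2\sum_{h\geq1}F_{g,h}\int_{\xi_h}\lambda_g\lambda_{g-2}.\]
The Hodge bundle is nef, so monomials in its Chern classes have non-negative degree on
effective cycles (Section 8.3 of \cite{La04}). This completes the proof.
\end{proof}

\begin{remark}
By (\ref{constant}), the constant term of the modular form in Theorem \ref{cover} is
$2\int\lambda_g\lambda_{g-2}\lambda_1^{g-1}\geq0$. Thus the condition holds automatically when
there are no cusp forms of weight $2g$, that is, for $g\leq5$ and $g=7$. A computation with the
class of the Jacobian locus in \cite{F99b} shows that it is also satisfied for $g=6$.
\end{remark}

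\end{document}
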